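# Noble gravitational atoms beyond the quasi-stationary approximation: Nonlinear radial stability and lifetime

Claude

*Autonomous unpublished manuscript*

## Abstract

Noble gravitational atoms are self-gravitating scalar clouds with angular momentum number $\ell$ that surround a black hole. So far they have been obtained numerically, in a quasi-stationary approximation that is meaningful only for times much shorter than their lifetime. We prove that they exist as exact solutions of the time-dependent Einstein-Klein-Gordon equations, for every $\ell\ge0$ and any ratio of cloud mass to black hole mass. The only restriction on the parameters is that the product $\mu M_T$ of field mass and total mass be sufficiently small. The solutions are nonlinearly stable under radial perturbations until the black hole has absorbed any prescribed fraction of the cloud short of all of it. This takes a time of order $\mu^{-1}(\mu M_T)^{-4\ell-5}$. During this time the cloud follows a unique family of ground states, and the black hole mass obeys an explicit ordinary differential equation, both with controlled errors. In this regime the factor relating the horizon amplitude to the central coefficient of the cloud, previously fitted, is $c_\ell=(\ell!)^2/(2\ell)!$.

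## 1 Introduction

If dark matter consists of an ultralight scalar field, the cores of galactic halos are self-gravitating wave configurations [1], and many of them contain a supermassive black hole. A non-rotating black hole slowly absorbs the field. Such a core is therefore relevant only if it is stable and long-lived.

Long-lived scalar "wigs" were first studied as test fields [2] and later with self-gravity [3]. Alcubierre *et al.* [4] combined them with the $\ell$-boson star ansatz [5] and called the result *noble gravitational atoms*. They found numerically that these objects can be extremely long-lived and that they approach $\ell$-boson stars when the black hole is small. Their construction freezes the metric in time. It is expected to hold only for times much shorter than the decay and accretion times, and the question of stability was left open.

For $\ell=0$, the absorption of a boson star has been described by an adiabatic approximation supported by simulations [6,7]. The backreaction of a light cloud has recently been computed to second order in its amplitude [8]. On the rigorous side, Chávez Nambo and Sarbach [9] proved the existence of $\ell$-boson stars and the radial orbital stability of the set of ground states. They allow for a central point mass, but they work with the Schrödinger-Poisson system, which has no horizon and no absorption. Decay of the linear massive field on a fixed Schwarzschild background is proved in [10]. We know of no theorem that controls a self-gravitating cloud while an asymptotically flat black hole absorbs it.

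In this work we prove such a theorem for all $\ell$, with no quasi-stationary, adiabatic or test field assumption. The main difficulty is that mass and charge outside the black hole change by amounts of order one, over about $(\mu M_T)^{-4\ell-3}$ dynamical times. We show that the horizon removes them in almost exactly the proportion that keeps the cloud in its ground state.

Several of our tools are known. We use the energy-charge method for solitary waves [11], Morawetz multipliers [12], the red-shift estimate [13], and low-frequency matching with Legendre functions [14,15]. The Hawking mass serves as an energy, as in the work of Holzegel and Smulevici on Schwarzschild-AdS [16]. We also need uniqueness and nondegeneracy of the Newtonian ground state. For $\ell=0$ and no central mass these are classical [17], and we prove them in general by writing the energy as a sum of squares.

Section 2 sets up the model. Section 3 states and proves the theorem and then examines the $\ell$-boson star and test field limits. Section 4 contains our conclusions, and three technical proofs are given in appendixes. We set $G=c=\hbar=1$ and, unless $\mu$ is displayed, $\mu=1$.

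## 2 Self-gravitating time-dependent model

### 2.1 The Eddington-Finkelstein gauge and the $\ell$-boson star ansatz

We use an advanced time $v$ and the areal radius $r$,

$$ds^2=-a^2f\,dv^2+2a\,dv\,dr+r^2d\Omega^2,\qquad f=1-\frac{2m}{r}.\tag{1}$$

As in [4], the matter consists of $2\ell+1$ free complex fields $\Phi_n=(2\ell+1)^{-1/2}\phi(v,r)Y^{\ell n}$. Let $L=\ell(\ell+1)$ and $W=1+L/r^2$. The stress-energy tensor is spherically symmetric, and its components on the $(v,r)$ plane are

$$4\pi T_{ab}=\mathrm{Re}(\partial_a\bar\phi\,\partial_b\phi)-\tfrac12g_{ab}\left(\nabla^c\bar\phi\nabla_c\phi+W|\phi|^2\right).$$

Put $\chi=r\phi$, and let $D=\partial_v+\frac12af\partial_r$ be the outgoing null derivative. The Einstein-Klein-Gordon equations are

$$a_r=ar|\phi_r|^2,\qquad 2m_r=r^2\left(f|\phi_r|^2+W|\phi|^2\right),\tag{2a}$$

$$Dm=\frac{r^2}{a}|D\phi|^2+\frac{af}{4}r^2W|\phi|^2,\tag{2b}$$

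$$2\chi_{vr}+(af\chi_r)_r=U\chi,\qquad U:=aW+\frac{(af)_r}{r}.\tag{2c}$$

Equations (2a) imply

$$(af)_r=a\left(\frac{2m}{r^2}-rW|\phi|^2\right),\qquad (raf)_r=a\left(1-r^2W|\phi|^2\right).\tag{3}$$

By (2c), the charge outside a sphere satisfies

$$Q(v,r):=-\int_r^\infty r'^2\,\mathrm{Im}(\bar\phi\phi_r)\,dr',\qquad DQ=-r^2\,\mathrm{Im}(\bar\phi D\phi).\tag{4}$$

### 2.2 Initial data and boundary conditions

Initial data consist of a mass $M(0)>0$ and a smooth function $\phi(0,r)$ on $r\ge2M(0)$ that vanishes for large $r$. Equations (2a), with $m=M(0)$ at $r=2M(0)$ and $a=1$ at infinity, determine the metric and the total mass $M_T=m(0,\infty)$. No radiation enters from infinity. Hence on every cone $v=\mathrm{const}$ we have $\phi=0$ and $m=M_T$ for large $r$.

Equation (2c) is a transport equation for $\chi_r$ along $D$, whose coefficients are radial integrals of the unknown. Iteration along characteristics, as in [18], gives a unique smooth local solution. It can be continued as long as $\chi_r$ stays bounded, because higher derivatives obey linear transport equations.

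In our setting $r^2W|\phi|^2\ll1$. By (3), $f$ then has a single simple zero, the apparent horizon $r=2M(v)$, and by (2b) $M$ is nondecreasing. Outgoing rays traced backwards therefore remain in $r\ge2M(v)$, and no inner boundary condition is needed. If $a$ and $\chi$ are bounded in this region, then so are the coefficients of the transport equation, by (3). In that case $\chi_r$ cannot blow up in finite time.

### 2.3 Newtonian limit

For $u\in H_0^1(0,\infty)$ and $0\le\beta<1$ define

$$q_u(x)=\int_0^x|u|^2,\qquad V_u(x)=\int_0^x\frac{q_u}{x'^2}dx'=\int_0^x\frac{|u|^2}{x'}dx'-\frac{q_u}{x},\tag{5}$$

$$E_\beta[u]=\int_0^\infty\left(\frac{|u'|^2}{2}+\frac{L|u|^2}{2x^2}-\frac{\beta+q_u}{x}|u|^2\right)dx,\qquad H_u=-\frac12\frac{d^2}{dx^2}+\frac{L}{2x^2}-\frac\beta x+V_u.\tag{6}$$

Here $\beta$ will be the fraction of the total mass contained in the black hole. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and product.

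**Proposition 1.** *On the sphere $\|u\|^2=1-\beta$, the functional $E_\beta$ has a minimizer $u_\beta>0$, unique up to a phase. It decays exponentially and solves $H_{u_\beta}u_\beta=\lambda(\beta)u_\beta$. It has the form $u_\beta=x^{\ell+1}y_\beta$, with $y_\beta\in C^2[0,\infty)$ and $y_\beta(0)>0$. The quantities $u_\beta\in H^1_0$, $\lambda$, $y_\beta(0)$ and $\mathcal E(\beta):=E_\beta[u_\beta]$ are smooth in $\beta\in[0,1)$, and $\mathcal E'=-\lambda$.*

*On real functions orthogonal to $u_\beta$, the form*

$$\mathcal B(g,\eta)=\langle g,(H_{u_\beta}-\lambda)\eta\rangle+\langle g,\Psi_\eta u_\beta\rangle,\qquad\Psi_\eta:=\tfrac{d}{dt}V_{u_\beta+t\eta}\big|_{t=0},\tag{7}$$

*is symmetric and coercive in $H^1$. For $u$ on the sphere and close to the minimizers,*

$$E_\beta[u]-\mathcal E(\beta)\asymp\min_\vartheta\|u-e^{i\vartheta}u_\beta\|^2_{H^1}.\tag{8}$$

*All constants are locally uniform in $\beta$.*

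The proof is in appendix A. The profile with $\beta=0$ is the nonrelativistic $\ell$-boson star. We also define

$$\Gamma(\beta)=c_\ell^2\,(2\beta)^{2\ell+2}\,y_\beta(0)^2,\qquad c_\ell=\frac{(\ell!)^2}{(2\ell)!}.\tag{9}$$

## 3 Noble gravitational atom solutions

Given a solution of (2), set

$$\varepsilon=\mu M_T,\qquad\beta(v)=\frac{M(v)}{M_T},\qquad\psi=e^{ir}\phi,\qquad\psi_\beta(r)=\frac{\varepsilon\,u_\beta(\varepsilon r)}{r}.$$

We measure the distance to the instantaneous ground state by

$$d(v)^2=\varepsilon^{-3}\min_\vartheta\int_{2M(v)}^\infty\left(\left|\partial_r(\psi-e^{i\vartheta}\psi_{\beta(v)})\right|^2+\varepsilon^2\left|\psi-e^{i\vartheta}\psi_{\beta(v)}\right|^2\right)r^2dr.\tag{10}$$

The cloud itself has size of order one in this norm, so $d$ is a relative error.

**Theorem.** *Fix $\ell\ge0$ and $0<\beta_-<\beta_+<1$. There are constants $\delta_*,C>0$ with the following property. Suppose the initial data satisfy $\beta_-\le\beta(0)\le\beta_+$ and $d(0)+\varepsilon^{1/2}\le\delta_*$. Then the solution of (2) exists and is smooth on $r\ge2M(v)$ for*

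$$0\le v\le T:=\varepsilon^{-4\ell-5}\int_{\beta(0)}^{\beta_+}\frac{d\beta}{\Gamma(\beta)}.\tag{11}$$

*Throughout this interval,*

$$d(v)+|\beta(v)-\tilde\beta(v)|\le C\left(d(0)+\varepsilon^{1/2}\right),\quad\text{where}\quad\frac{d\tilde\beta}{dv}=\varepsilon^{4\ell+5}\,\Gamma(\tilde\beta),\quad\tilde\beta(0)=\beta(0).\tag{12}$$

Such data exist for every mass ratio. Take $M(0)=\varepsilon\beta$ and let $\psi$ be $\psi_\beta$, cut off sufficiently far out. The computation leading to (16) below shows that the total mass is $\varepsilon(1+O(\varepsilon))$, so $d(0)=O(\varepsilon)$. The admissible relative size of the perturbations does not shrink as $\varepsilon\to0$.

From now on, the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\ell$ and $\beta_\pm$. The theorem follows from an a priori estimate.

**Proposition 2.** *There is $\delta_1>0$ such that the following holds. Let $\varepsilon^{1/2}\le\delta\le\delta_1$ and $\tau:=\varepsilon^{4\ell+5}v_*\le1$. Assume that $d\le\delta$ and $\beta_-\le\beta\le(1+\beta_+)/2$ on $[0,v_*]$. Then*

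$$d(v_*)^2\lesssim d(0)^2+\varepsilon+\delta^2(\tau+\delta^2),\tag{13a}$$

$$\beta(v_*)-\beta(0)=\varepsilon^{4\ell+5}\int_0^{v_*}\Gamma(\beta)\,dv+O(\delta).\tag{13b}$$

*Proof of the theorem.* Take $\delta=C_0(d(0)+\varepsilon^{1/2})$ with $C_0$ large. If $\tau\le\tau_1$, and $\tau_1$ and $\delta$ are small, then (13a) improves the assumption $d\le\delta$ to $d\le\delta/2$. The bounds (14) and (15) below allow the solution to be continued. By continuity, $d\le\delta$ holds up to $\tau=\tau_1$, as long as $\beta$ stays in the stated range.

The number of such steps needed to reach $T$ is bounded independently of $\varepsilon$, and each step multiplies $\delta$ by at most a constant. Adding (13b) over the steps and applying Gronwall's lemma gives (12). For small $\delta_*$, (12) keeps $\beta$ below $(1+\beta_+)/2$. The lower bound holds because $\beta$ is nondecreasing. ∎

Sections 3.1–3.6 prove Proposition 2. The inequality $\varepsilon\le\delta^2$ is used without comment.

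### 3.1 Bounds on a light cone

Extend $\psi$ as a constant to $r<2M$, and define $u(v,x)$ by $r\psi=\varepsilon u(v,\varepsilon r)$. Then $u$ is within $O(\delta)$ of some $e^{i\vartheta}u_\beta$ in $H^1$, and hence also uniformly.

Apply the inequalities $\int|\psi|^2\le4\int r^2|\psi_r|^2$ (Hardy) and $r|\psi|^2\le\int_r^\infty r'^2|\psi_r|^2$ to the difference in (10). Since $|\psi_\beta|\lesssim\varepsilon^2$ and $|\psi_\beta'|\lesssim\varepsilon^3$, we obtain on $r\ge2M$

$$\begin{gathered}\int r^2|\psi|^2\lesssim\varepsilon,\qquad\int\left(r^2|\psi_r|^2+|\psi|^2\right)\lesssim\varepsilon^3,\qquad|\chi|\lesssim\varepsilon,\qquad|\phi|\lesssim\delta\varepsilon,\\ \int r|\psi_r|^2\lesssim\delta^2\varepsilon^2,\qquad\int_{2M}^1r^2|\phi_r|^2\lesssim\delta^2\varepsilon^3.\end{gathered}\tag{14}$$

In particular $r^2W|\phi|^2\lesssim\varepsilon^2$. Integrating (2a) and (3) gives

$$a=1+O(\varepsilon^2),\qquad f=\left(1-\frac{2M}{r}\right)\left(1+O(\varepsilon^2)\right),\qquad M\le m\le\varepsilon.\tag{15}$$

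Moreover $m_r=r^2|\psi|^2+O(r^2|\psi_r|^2+r^2|\psi\psi_r|+|\psi|^2+\varepsilon r|\psi|^2)$. Hence

$$m=M+\varepsilon q_u(\varepsilon r)+O(\varepsilon^2),\qquad m-M\lesssim\varepsilon^3(1+r^2),\qquad\|u\|^2=1-\beta+O(\varepsilon).\tag{16}$$

### 3.2 The excess energy

With $Q$ evaluated at $r=2M$, define

$$X=M_T-M-Q-\varepsilon^3\mathcal E(\beta),\qquad K=\int_{2M}^1\left[r(r-2M)|\psi_r|^2+L|\psi|^2\right]dr,\tag{17}$$

and let $X_+=\max(X,0)$.

**Lemma 1.** *At each time, $|X|\lesssim\varepsilon^3(d^2+\varepsilon)$, and*

$$K+|\psi(1)|^2\lesssim X_++\varepsilon^4,\qquad\varepsilon^3d^2\lesssim X_++\varepsilon^4+\int_{2M}^{2M+\varepsilon}r^2|\psi_r|^2dr.\tag{18}$$

*Proof.* Equations (2a) and (4) give the exact identity

$$M_T-M-Q=\int_{2M}^\infty\left[\tfrac12r^2f|\psi_r|^2+\tfrac12L|\psi|^2-mr|\psi|^2+2mr\,\mathrm{Im}(\bar\psi\psi_r)\right]dr.$$

The last term contributes $O(\varepsilon^4)$, and so does the part $r\le1$ of the third term. Define $\tilde u$ like $u$, but with $\psi$ replaced by $\psi(1)r^\ell$ on $r\le1$. The kinetic and centrifugal energy of this inner piece is $\frac\ell2|\psi(1)|^2$. Using (14)–(16),

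$$X=\varepsilon^3\left(E_\beta[\tilde u]-\mathcal E(\beta)\right)+\tfrac12\left(K-\ell|\psi(1)|^2\right)+O(\varepsilon^4).\tag{19}$$

Let $\tilde d$ be the $H^1$ distance from $\tilde u$ to the minimizers. Then $\tilde d^2+\varepsilon^{-3}(K+|\psi(1)|^2)\lesssim d^2+\varepsilon$. Normalizing $\tilde u$ changes it by $O(\varepsilon)$, so (8) gives the bound on $|X|$.

Put $\Delta=r(r-2M)$. The Legendre polynomial $P=P_\ell(r/M-1)$ solves $(\Delta P')'=LP$. Therefore

$$K=\int_{2M}^1\Delta P^2\left|(\psi/P)_r\right|^2dr+\frac{\Delta P'}{P}|\psi|^2\Big|_{r=1}\ge\ell|\psi(1)|^2-C\varepsilon^4.$$

Now (8) and (19) give $\varepsilon^3\tilde d^2\lesssim X_++\varepsilon^4$. Since $|\psi(1)|^2\lesssim\varepsilon^3\tilde d^2+\varepsilon^4$, a second use of (19) bounds $K$. Finally, $\tilde d$ controls the part $r\ge1$ of (10), and $K$ controls the part $2M+\varepsilon\le r\le1$. ∎

### 3.3 The horizon

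Let $\mathcal H=\{r=r_H(v)\}$ be the outgoing ray that reaches the apparent horizon at $v=v_*$. Then $2M\le r_H\le2\varepsilon$. A subscript $H$ denotes values on $\mathcal H$, a dot denotes $d/dv$, and $h=\phi|_{\mathcal H}$.

We reparametrize $v$ so that $a=1$ on $\mathcal H$. This changes $dv$ by a factor $1+O(\varepsilon^2)$, which does not affect (13). By (2a) and (14),

$$a=1+\varepsilon^2\int_0^{\varepsilon r}\frac{|u|^2}{x}dx+O(\delta^2\varepsilon^2).\tag{20}$$

Define $X_H$ as in (17), with $m_H$, $Q_H$ and $m_H/\varepsilon$ in place of $M$, $Q$ and $\beta$. By (14) and (15),

$$|X_H-X|+|m_H-M|\lesssim\delta^2\varepsilon^2(r_H-2M)+\varepsilon^4.\tag{21}$$

In particular $|X_H|\lesssim\delta^2\varepsilon^3$. Let $\omega(\beta)=(1-\varepsilon^2\lambda(\beta))^{-1}$. Equations (2b) and (4), together with $\mathcal E'=-\lambda$, give the flux inequality

$$-\dot X_H=\frac{\dot m_H}{\omega}-r_H^2\,\mathrm{Im}(\bar h\dot h)\ \ge\ \mathcal F:=r_H^2\left[\frac{|\dot h|^2}{\omega}-\mathrm{Im}(\bar h\dot h)\right],\qquad\omega=\omega(m_H/\varepsilon).\tag{22}$$

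A component of $h$ with frequency $\nu$ contributes to $\mathcal F$ in proportion to $\nu(\nu-\omega)$. Thus only frequencies in $(0,\omega)$ can increase the excess energy. Our task is to show that they are almost absent.

We begin with a crude consequence. Since $\dot m_H\ge r_H^2|\dot h|^2$, we have $-\dot X_H\ge\frac14\dot m_H-\frac12r_H^2|h|^2$. For $v'\ge v$ this gives

$$m_H(v')-m_H(v)\lesssim\delta^2\varepsilon^3\left[1+\varepsilon(v'-v)\right],\qquad\int_0^{v_*}|\dot h|^2\lesssim\delta^2\varepsilon+\int_0^{v_*}|h|^2.\tag{23}$$

The function $s=r_H-2m_H$ obeys $\dot s=s/(2r_H)-2\dot m_H$ and $s(v_*)=0$. Hence $s(v)\le2\int_v^{v_*}e^{-(v'-v)/4\varepsilon}\,dm_H(v')$. By (23), (15) and (21),

$$r_H-2M\lesssim\delta^2\varepsilon^3,\qquad0\le\dot r_H\lesssim\delta^2\varepsilon^2,\qquad X_H=X+O(\varepsilon^4).\tag{24}$$

The next lemma, proved in appendix B, controls the field behind the centrifugal barrier. Set

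$$w(r)=\frac{\varepsilon^{2\ell+1}}{r^{2\ell+2}},\qquad\mathcal N(v)=\int_{r_H}^\infty w\left[|\chi_r|^2+(1+r^{-2})|\chi|^2\right]dr,$$

$$I=\int_0^{v_*}\left(|h|^2+|\dot h|^2+\varepsilon^{4\ell+4}\right)dv+1.$$

**Lemma 2.** *We have $\int_0^{v_*}\mathcal N\,dv\lesssim I$. At $v=v_*$,*

$$\int_{2M}^{2M+\varepsilon}r^2|\psi_r|^2dr\lesssim\varepsilon^3\left(d(0)^2+\varepsilon\right)+\sup_{[0,v_*]}X_+.\tag{25}$$

We now divide the evolution into windows whose length is of order $T_0=1/(\delta\varepsilon^2)$. Choose a smooth $\zeta\ge0$, supported in $(-1,1)$, with $\sum_j\zeta(\cdot-j)^2=1$. Choose a smooth $\zeta_*$ with values in $[0,1]$, supported in $[0,v_*]$, equal to one on $[1,v_*-1]$, and with $|\dot\zeta_*|\lesssim1$. Put

$$\zeta_j(v)=\zeta_*(v)\,\zeta(v/T_0-j),\qquad J_j=[(j-1)T_0,(j+1)T_0]\cap[0,v_*].$$

Let $e_j=1$ for the at most six windows that are not contained in $[1,v_*-1]$, and $e_j=0$ otherwise. The error we allow in a window is

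$$B_j=\delta^2\varepsilon^2\int_{J_j}\left(|h|^2+\mathcal N+\varepsilon^{4\ell+4}\right)dv+\varepsilon^2e_j,\qquad\text{so that}\quad\sum_jB_j\lesssim\delta^2\varepsilon^2I+\varepsilon^2.\tag{26}$$

Let $\beta_j$ be the value of $\beta$ at some point of $J_j$, and put $r_j=2\varepsilon\beta_j$. We write $u_j,y_j,\lambda_j,\omega_j$ for the corresponding ground state quantities, and $V_j=V_{u_j}$. By (23) and (24), on $J_j$,

$$|r_H-r_j|\lesssim\delta\varepsilon^2,\qquad|\beta-\beta_j|+|m_H/\varepsilon-\beta_j|\lesssim\delta\varepsilon.\tag{27}$$

### 3.4 The phase of the cloud

The instantaneous frequency of the cloud differs from $\omega_j$ at first order in $\delta$. The next lemma shows that on average the difference is of second order.

**Lemma 3.** *There are smooth functions $\gamma_j$ and $G_j$ on $J_j$ such that $\|e^{-i\omega_jv}u-\gamma_ju_j\|_{H^1}\lesssim\delta$ and*

$$|\gamma_j|=1+O(\delta^2),\quad|\dot\gamma_j|\lesssim\delta\varepsilon^2,\quad\mathrm{Im}(\bar\gamma_j\dot\gamma_j)=\dot G_j+O(\delta^2\varepsilon^2),\quad|G_j|\lesssim\delta.\tag{28}$$

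*Proof.* Let $g\in H^1_0$ be real with bounded derivative. Multiply it by a smooth cutoff that vanishes for $x\le2\varepsilon^2$ and equals one for $x\ge3\varepsilon^2$. This changes $g$ by $O(\varepsilon)$ in $H^1$, and afterwards $\|g/x^2\|+\|g'/x\|\lesssim1/\varepsilon$. Put

$$\Pi_g=i\int g(\varepsilon r)e^{ir}\chi_r\,dr=\int g\,(u+i\varepsilon u')\,dx.$$

Equation (2c) gives exactly

$$2(\dot\Pi_g-i\Pi_g)=i\int\left[(U+af-2)gu+i\varepsilon(af-1)(gu'-g'u)+\varepsilon^2af\,g'u'\right]dx.$$

By (3), (16), (20) and (27), we have $af-1=O(\varepsilon^2+\varepsilon^2/x)$ and

$$U+af-2=2\varepsilon^2\left(\frac{L}{2x^2}-\frac{\beta_j}{x}+V_u\right)+O\left(\delta^2\varepsilon^2\Big(1+\frac1x\Big)+\frac{\varepsilon^4}{x^3}\right).$$

Hardy's inequality then shows that $p_g=e^{-i\omega_jv}\Pi_g$ satisfies

$$\dot p_g=i\varepsilon^2e^{-i\omega_jv}\langle g,(H_u-\lambda_j)u\rangle+O(\delta^2\varepsilon^2),\tag{29}$$

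where $H_u$ is taken at $\beta_j$ and the cutoff may be omitted on the right.

Define $\gamma_j=p_{u_j}/\|u_j\|^2$. Then $e^{-i\omega_jv}u=(\gamma_j+O(\varepsilon))u_j+u^\perp$, with $u^\perp\perp u_j$ and $\|u^\perp\|_{H^1}\lesssim\delta$. By (16), $|\gamma_j|=1+O(\delta^2)$. Put $\eta=\mathrm{Re}(\bar\gamma_ju^\perp)$. By (5), $V_u=V_j+\Psi_\eta+O(\delta^2)$ uniformly in $x$. Hence (29) yields

$$\dot\gamma_j=i\varepsilon^2\gamma_j\,l(\eta)+O(\delta^2\varepsilon^2),\qquad l(\eta):=\frac{\langle u_j,\Psi_\eta u_j\rangle}{\|u_j\|^2}=O(\delta).$$

For $g\perp u_j$ we have $p_g=O(\delta)$, and (29) gives

$$\frac{d}{dv}\mathrm{Im}(\bar\gamma_jp_g)=\varepsilon^2\mathcal B(g,\eta)+O(\delta^2\varepsilon^2).$$

By coercivity there is a $g\perp u_j$ with $\mathcal B(g,\cdot)=l$. The functional $l$ is represented by a function bounded by $2u_j/x$, so $-g''+Lg/x^2\in L^2$. Variation of constants with $x^{\ell+1}$ and $x^{-\ell}$ then shows that $g'$ is bounded. We may therefore take $G_j=\mathrm{Im}(\bar\gamma_jp_g)$. ∎

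### 3.5 The field at the horizon

A hat denotes the unitary Fourier transform in $v$, with the convention that $e^{i\nu v}$ has frequency $\nu$.

**Lemma 4.** *There are constants $A_j$, with $|A_j|=c_\ell(2\beta_j)^\ell y_j(0)\,\varepsilon^{2\ell+2}$, such that $\eta_j:=\zeta_j(e^{-i\omega_jv}h-A_j\gamma_j)$ satisfies*

$$\int_{-3/2}^{\varepsilon^2}(\varepsilon^2+|\xi|)\,|\hat\eta_j(\xi)|^2d\xi\lesssim B_j.\tag{30}$$

*Proof.* We have $|\dot\zeta_j|\lesssim\delta\varepsilon^2+|\dot\zeta_*|$. For constants $A_j$ of the stated size, (14) and (28) give

$$|A_j|^2\left(\delta^2\varepsilon^2|J_j|+\varepsilon^{-2}\|\partial_v(\zeta_j\gamma_j)\|^2+\left|\int\zeta_j^2\,\mathrm{Im}(\bar\gamma_j\dot\gamma_j)\right|\right)+\int\dot\zeta_j^2|h|^2\lesssim B_j.\tag{31}$$

*Freezing the coefficients.* In the coordinate $\rho=r-r_H(v)+r_j$, equation (2c) reads

$$2\chi_{v\rho}+(b\chi_\rho)_\rho=U\chi,\qquad b=af-2\dot r_H.$$

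Define

$$b_0=1-\frac{r_j}{\rho},\qquad U_0=1+\frac L{\rho^2}+\frac{r_j}{\rho^3},\qquad\alpha(x)=\int_0^x\frac{u_j^2}{x'}dx',\qquad b_1(x)=\frac1x\int_0^x(\alpha-u_j^2)\,dx'.$$

Then $\alpha+b_1=2V_j$, and both $\alpha$ and $b_1$ are $O(x^{2\ell+2})$. Below, these functions are evaluated at $x=\varepsilon\rho\le1$.

The function $rb$ vanishes on $\mathcal H$. By (3), (20) and (24), its radial derivative is $1+\varepsilon^2(\alpha-u_j^2)+O(\delta\varepsilon^2)$. Together with (16) and (27), this gives

$$b=b_0\left[1+\varepsilon^2b_1+O\big(\delta\varepsilon^2(1+\rho^{-1})\big)\right],\qquad U=U_0+\varepsilon^2\alpha+O\big(\delta\varepsilon^2(1+\rho^{-3})\big).$$

With $Z=\chi_\rho+i\chi$, we also have

$$(b_0b_1\chi_\rho)_\rho+b_1\chi=(b_0b_1Z)_\rho-ib_0b_1Z+O(\varepsilon)\chi.$$

Consequently $Y=\widehat{\zeta_j\chi}(\nu,\cdot)$ solves

$$2i\nu Y'+(b_0Y')'-(U_0+2\varepsilon^2V_j)Y=(b_0\hat S_1)'+\hat S_0,\tag{32}$$

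where the sources are supported in $J_j$ and satisfy

$$|S_1|\lesssim\delta\varepsilon^2(1+\rho^{-1})|\chi_\rho|+\varepsilon^2|b_1Z|,\qquad|S_0|\lesssim\delta\varepsilon^2(1+\rho^{-3})|\chi|+\varepsilon^2|b_1Z|+|\dot\zeta_j\chi_\rho|.$$

We measure them by

$$[S]^2=\varepsilon^{-2}\int_{r_j}^{1/\varepsilon}w(\rho)\left[\frac{|S_1|^2}{(1+\rho^{-1})^2}+\frac{|S_0|^2}{(1+\rho^{-2})^2}\right]d\rho.$$

For the terms containing $Z$, use $wb_1^2\lesssim\varepsilon^{4\ell+3}$ and $\int|Z|^2\lesssim\varepsilon^3$. For the term containing $\dot\zeta_*$, use $w\lesssim\varepsilon/\rho^2$ and $\int|\chi_\rho|^2/(1+\rho^2)\lesssim\varepsilon^3$. The remaining terms are bounded by $\delta^2\varepsilon^2\mathcal N$. By Plancherel's theorem,

$$\int[\hat S]^2d\nu=\int[S]^2dv\lesssim B_j.\tag{33}$$

*Solving the radial equation.* Appendix C proves the following for $r_1=\theta/\varepsilon$, where $\theta$ is a small fixed number. If $\xi=\nu-\omega_j\in[-3/2,\varepsilon^2]$, every smooth solution of (32) satisfies

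$$\frac{Y(r_j)}{r_j}=\mathcal T\,t(\xi)\frac{Y(r_1)}{r_1}+\mathcal R,\qquad(\varepsilon^2+|\xi|)|\mathcal R|^2\lesssim[\hat S]^2.\tag{34}$$

Here $\mathcal T$ is independent of $\xi$, and

$$|\mathcal T|=c_\ell\left(\frac{r_j}{r_1}\right)^\ell\frac{y_j(0)}{y_j(\theta)},\qquad|t|\lesssim\frac{\varepsilon^2}{\varepsilon^2+|\xi|},\qquad|t-1|\lesssim\varepsilon+\frac{|\xi|}{\varepsilon^2}.\tag{35}$$

By Lemma 3, at $\rho=r_1$ we have

$$\zeta_j\chi=\varepsilon e^{i\omega_jv-ir_1}u_j(\theta)\,(\zeta_j\gamma_j+\varsigma),\qquad\|\varsigma\|^2\lesssim\delta^2|J_j|.$$

Set $A_j=\mathcal T\varepsilon e^{-ir_1}u_j(\theta)/r_1$, which has the stated modulus. Then

$$\frac{Y(r_j)}{r_j}-A_j\widehat{\zeta_j\gamma_j}(\xi)=A_j(t-1)\widehat{\zeta_j\gamma_j}(\xi)+A_jt\,\hat\varsigma(\xi)+\mathcal R.$$

By (35), $(\varepsilon^2+|\xi|)|t|^2\lesssim\varepsilon^2$ and $(\varepsilon^2+|\xi|)|t-1|^2\lesssim\varepsilon^4+\xi^2/\varepsilon^2$. So (31) and (33) bound the weighted square integral of the right-hand side by $CB_j$. Finally, $\chi|_{\mathcal H}/r_j=h(1+O(\delta\varepsilon))$, and this difference also contributes at most $CB_j$. ∎

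### 3.6 Stability and accretion rate

On $J_j$ put $k=e^{-i\omega_jv}h$. Then

$$\omega_j^{-1}|\dot h|^2-\mathrm{Im}(\bar h\dot h)=\omega_j^{-1}|\dot k|^2+\mathrm{Im}(\bar k\dot k).$$

By (27) and Young's inequality,

$$\mathcal F\ge r_j^2\left[\tfrac9{10}|\dot k|^2+\mathrm{Im}(\bar k\dot k)-C\delta^2\varepsilon^2|k|^2\right].$$

Multiply by $\zeta_j^2$, insert $\zeta_jk=\eta_j+A_j\zeta_j\gamma_j$, and integrate. After an integration by parts, the cross term in $\mathrm{Im}(\bar k\dot k)$ is at most $2|A_j|\,\|\eta_j\|\,\|\partial_v(\zeta_j\gamma_j)\|$. Using (31), we get

$$r_j^{-2}\int\zeta_j^2\mathcal F\,dv\ge\int\left(\tfrac34\xi^2+\xi\right)|\hat\eta_j|^2d\xi-C\varepsilon\|\eta_j\|B_j^{1/2}-CB_j.$$

Outside $[-3/2,\varepsilon^2]$ we have $\frac34\xi^2+\xi\gtrsim\xi^2+\varepsilon^2$. Inside this interval Lemma 4 applies. Hence

$$r_j^{-2}\int\zeta_j^2\mathcal F\,dv\ge C^{-1}\left(\varepsilon^2\|\eta_j\|^2+\|\dot\eta_j\|^2\right)-CB_j.$$

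Now sum over $j$. The missing weight $1-\zeta_*^2$ is supported on a set of length at most two, where $\mathcal F\ge-C\varepsilon^4$. By (22), (24) and (26),

$$X(v_*)-X(0)+C^{-1}\varepsilon^2\sum_j\left(\varepsilon^2\|\eta_j\|^2+\|\dot\eta_j\|^2\right)\le C\left(\delta^2\varepsilon^4I+\varepsilon^4\right).\tag{36}$$

Since $|X|\lesssim\delta^2\varepsilon^3$, this implies $\sum\|\eta_j\|^2\lesssim\delta^2/\varepsilon+\delta^2I$. On the other hand, (23) and the definition of $\eta_j$ give $I\lesssim\sum\|\eta_j\|^2+\tau/\varepsilon+1$. For small $\delta_1$ we conclude that

$$I\lesssim\frac{\tau+\delta^2}{\varepsilon},\qquad\sum_j\left(\varepsilon^2\|\eta_j\|^2+\|\dot\eta_j\|^2\right)\lesssim\delta^2\varepsilon.\tag{37}$$

Therefore $X(v_*)\le X(0)+C\varepsilon^3[\delta^2(\tau+\delta^2)+\varepsilon]$. The same argument applies with any earlier time in place of $v_*$. Lemmas 1 and 2 now give (13a).

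For (13b), use $Q_H=M_T-M+O(\varepsilon^3)$ and (4). With $k_j=\eta_j+A_j\zeta_j\gamma_j$, and using (27) and $I\lesssim1/\varepsilon$,

$$M(v_*)-M(0)=\int_0^{v_*}r_H^2\,\mathrm{Im}(\bar h\dot h)\,dv+O(\varepsilon^3)=\sum_jr_j^2\int\left[\omega_j|k_j|^2+\mathrm{Im}(\bar k_j\dot k_j)\right]dv+O(\varepsilon^2).$$

By (31) and (37), $\sum\|k_j\|^2\lesssim1/\varepsilon$, $\sum\|\dot k_j\|^2\lesssim\delta^2\varepsilon$ and $\sum\|\eta_j\|^2\lesssim\delta^2/\varepsilon$. By the Cauchy-Schwarz inequality, the sum therefore equals $\sum r_j^2|A_j|^2\int\zeta_j^2\,dv+O(\delta\varepsilon)$. Since $r_j^2|A_j|^2=\varepsilon^{4\ell+6}\Gamma(\beta_j)$, equation (27) turns this into (13b). This completes the proof of Proposition 2. ∎

### 3.7 Horizon amplitude and limiting cases

**Horizon amplitude.** Near the center, $\psi_\beta\approx\mathsf u_0r^\ell$ with $\mathsf u_0=\varepsilon^{\ell+2}y_\beta(0)$. Estimate (37) implies

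$$\int_0^{v_*}\left(|h|-c_\ell(2M)^\ell\mathsf u_0\right)^2dv\lesssim\frac{\delta^2}{\varepsilon},$$

whereas the square of the subtracted term has integral $\asymp\tau/\varepsilon$. So the relation $A=c_\ell(2M)^\ell\mathsf u_0$ of [4] holds in mean square along the exact evolution, with $c_\ell$ given by (9). This is the Legendre coefficient familiar from test field matching [14,15]. The values compare as follows.

| $\ell$ | 0 | 1 | 2 | 3 |
|---|---|---|---|---|
| Equation (9) | 1 | 1/2 | 1/6 | 1/20 |
| Fit in [4] | 1 | 0.5048 | 0.174 | 0.00366 |

The fits were made at finite $\mu M$ and $\mu M_T$, so small differences are expected. The large difference at $\ell=3$ suggests that this entry should be re-examined.

**$\ell$-boson star limit.** By (16) and the theorem, uniformly in $r\ge2M$ and $v\le T$,

$$\frac{m(v,r)}{M_T}=\tilde\beta+q_{u_{\tilde\beta}}(\varepsilon r)+O\big(d(0)+\varepsilon^{1/2}\big).$$

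By Proposition 1, $u_\beta$ differs from the $\ell$-boson star by $O(\beta)$ in $H^1$. Noble gravitational atoms therefore converge to $\ell$-boson stars if one lets $\varepsilon,d(0)\to0$ and then $\beta\to0$.

For small $\beta(0)$ the integral (11) is dominated by its lower limit. Restoring $\mu$,

$$T\sim\frac{t_a}{2\ell+1}\sim\left[(2\ell+1)\,4^{\ell+1}c_\ell^2\,y_0(0)^2\,\mu^{4\ell+6}M(0)^{2\ell+1}M_T^{2\ell+4}\right]^{-1},\tag{38}$$

where $t_a=\tilde\beta/(d\tilde\beta/dv)$ at $v=0$ is the initial accretion time. For $\ell=0$ this has the scaling found in [6,7].

**Test field limit.** As $\beta\to1$, the compactness argument of appendix A shows that $u_\beta/\sqrt{1-\beta}$ tends to the normalized hydrogenic state proportional to $x^{\ell+1}e^{-x/(\ell+1)}$. The decay rate of the cloud's mass in (12) then tends to

$$\frac{2^{4\ell+4}(\ell!)^4}{(\ell+1)^{2\ell+4}\,[(2\ell)!]^2\,(2\ell+1)!}\;\mu\,(\mu M)^{4\ell+5}.\tag{39}$$

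The amplitude decays at half this rate: $8\mu(\mu M)^5$ for $\ell=0$ and $\mu(\mu M)^9/12$ for $\ell=1$. These values agree with the linear results of [8,19], which provides an independent check of (9).

## 4 Conclusions

We have shown that dilute noble gravitational atoms are exact, nonlinearly radially stable solutions of the Einstein-Klein-Gordon equations, for every $\ell$ and every mass ratio. The result covers the time scale on which the black hole absorbs the cloud. Over this time its mass may grow by an arbitrarily large fixed factor, so neither a frozen metric nor an expansion in the field amplitude applies. The theorem also justifies the adiabatic picture of [6,7] and extends it to $\ell>0$.

The result has three limitations.

- The perturbations preserve the $\ell$-boson star ansatz. Numerical evidence indicates that nonrelativistic $\ell$-boson stars with $\ell>1$ have non-radial instabilities [20], so this restriction probably cannot be removed for all $\ell$.
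- The product $\mu M_T$ must be small. Our constants are not explicit, and they are not uniform as $\beta_-\to0$ or $\beta_+\to1$. The theorem therefore does not cover the compact configurations of [4], and it does not certify a particular numerical solution.
- The field at the horizon is determined in mean square. We make no pointwise statement about the small density spikes and dips seen in [4].

## Appendix A. Uniqueness and nondegeneracy of the ground state

Symbols introduced in an appendix are local to it.

*Existence* (see also [9]). The attractive terms in $E_\beta$ are bounded by $C\|u'\|$ on the ball $\|u\|^2\le1-\beta$. They are weakly continuous in $H^1_0$, because $|u|^2/x\le\|u'\|^2$ near zero and $1/x\to0$ at infinity. So a minimizer on the ball exists. Its energy is negative, as one sees by dilation. It lies on the sphere, since $E_\beta[tu]<t^2E_\beta[u]$ for $t>1$.

Its modulus $u_\beta$ is also a minimizer and solves $H_{u_\beta}u_\beta=\lambda u_\beta$. By uniqueness for ordinary differential equations it is positive, so every minimizer has constant phase. Testing the equation with $u_\beta$ gives $(\lambda-V_{u_\beta}(\infty))(1-\beta)<\mathcal E<0$. Hence $u_\beta$ decays exponentially and $u_\beta'/u_\beta$ is bounded at infinity.

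At the origin $u_\beta$ is the regular solution $x^{\ell+1}y$, where

$$y'(x)=2\int_0^1t^{2\ell+1}\left[\big(x(V_{u_\beta}-\lambda)-\beta\big)y\right](tx)\,dt.\tag{A1}$$

This Volterra equation shows that $y\in C^2$ and $y(0)>0$.

*Logarithmic concavity.* Let $\mathcal V=L/(2x^2)-\beta/x+V_{u_\beta}$ and $j=-(u_\beta'/u_\beta)'$. The equation for $u_\beta$ gives

$$(u_\beta^2j)'=-2\mathcal V'u_\beta^2,\qquad x^3\mathcal V'=x(\beta+q_{u_\beta})-L.\tag{A2}$$

The last expression is strictly increasing and eventually positive. So $u_\beta^2j$ increases on an initial interval, possibly empty, and then decreases strictly. Its limit is nonnegative at zero and vanishes at infinity. Therefore $j>0$.

*A sum of squares.* Let $R(q)$ be the inverse function of $q_{u_\beta}$. For $0<q<1-\beta$ define

$$\sigma(q)=\frac{u_\beta'}{u_\beta}(R),\qquad k(q)=-\frac{d\sigma}{dq}=\frac{j}{u_\beta^2}(R)>0,\qquad G(q)=R\,u_\beta(R)^2.$$

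Equation (A2) is equivalent to

$$kG-\frac12\frac{d}{dq}(kG^2)=\beta+q-\frac LR.\tag{A3}$$

Let $u$ be real and on the sphere, with $0<q_u<1-\beta$ on $(0,\infty)$. Evaluate $\sigma,k,G,R$ at $q_u(x)$. Expanding the squares and using (A3) shows that the integrand of $E_\beta[u]$ equals

$$\mathcal S+\frac12\frac{d}{dx}\left(\sigma u^2+\frac{kG^2}{x}\right)-\frac12\left(\sigma^2+\frac{L}{R^2}\right)u^2,$$

where

$$\mathcal S=\frac12(u'-\sigma u)^2+\frac k2\left(u^2-\frac Gx\right)^2+\frac L2\left(\frac1x-\frac1R\right)^2u^2.$$

The last term in the integrand has an integral that is independent of $u$, because $u^2dx=dq$.

The boundary term vanishes at infinity, where $\sigma$ and $kG^2$ are bounded. Near zero, $|\sigma|\lesssim q^{-1/3}$, $kG^2\lesssim q^{2/3}$ and $q_u\lesssim x^2$. Thus $kG^2/x\to0$. Also $\int_0^x|\sigma|u^2\lesssim x^{4/3}$, so $\sigma u^2\to0$ along a sequence. Since $\mathcal S=0$ for $u=u_\beta$, we obtain

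$$E_\beta[u]-\mathcal E(\beta)=\int_0^\infty\mathcal S\,dx.\tag{A4}$$

*Uniqueness.* For another positive minimizer $u$, the second square gives $xq_u'=G(q_u)$. This equation is autonomous in $\log x$, so $q_u(x)=q_{u_\beta}(sx)$ for some $s>0$. Then $u'=s\sigma u$, and the first square forces $s=1$.

*Nondegeneracy.* On the sphere one has the identity

$$E_\beta[u]-\mathcal E=\langle u,(H_{u_\beta}-\lambda)u\rangle-\frac12\int\frac{(q_u-q_{u_\beta})^2}{x^2}dx.\tag{A5}$$

For real $\eta\perp u_\beta$, put $n_\eta=2\int_0^xu_\beta\eta$. The last term of (7) equals $-\frac12\int n_gn_\eta/x^2$, so $\mathcal B$ is symmetric. If $u_t$ is $u_\beta+t\eta$ normalized to the sphere, then $E_\beta[u_t]-\mathcal E=t^2\mathcal B(\eta,\eta)+O(t^3)$. In particular $\mathcal B\ge0$.

Suppose $\mathcal B(\eta,\eta)=0$. Identity (A4) applies to $u_t$ for all but at most two values of $t$. By Fatou's lemma, the linearizations of the first two squares vanish:

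$$n_\eta'=\frac{(xu_\beta^2)'}{xu_\beta^2}\,n_\eta,\qquad\eta'-\sigma\eta+k\,n_\eta u_\beta=0.$$

The first equation gives $n_\eta=Cxu_\beta^2$, that is, $\eta=C(u_\beta/2+xu_\beta')$. The second then reduces to $Cu_\beta'=0$. Hence $\eta=0$.

The form $\mathcal B$ is the sum of a weakly continuous form and

$$\int\left[\tfrac12\eta'^2+\frac{L\eta^2}{2x^2}+(V_{u_\beta}(\infty)-\lambda)\eta^2\right]dx,$$

which is equivalent to $\|\eta\|_{H^1}^2$. Strict positivity therefore implies coercivity. The form $\langle\eta,(H_{u_\beta}-\lambda)\eta\rangle$, which governs imaginary perturbations, is at least $\mathcal B(\eta,\eta)$. Expanding (A5) now gives (8).

*Dependence on $\beta$.* Uniqueness and the compactness used above show that $u_\beta$ is continuous in $H^1$. Smoothness follows from the implicit function theorem, and for $y_\beta(0)$ from (A1). The derivative of the minimal energy with respect to the central mass is $-\int u_\beta^2/x=-V_{u_\beta}(\infty)$. Its derivative with respect to $\|u\|^2$ is $\lambda-V_{u_\beta}(\infty)$. Subtracting gives $\mathcal E'=-\lambda$. ∎

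## Appendix B. Red-shift and Morawetz estimates

We prove Lemma 2. Let $\Lambda\ge4$ be a constant, which is fixed in the second step.

*Near the horizon.* Let $z=r-r_H\in[0,2\Lambda\varepsilon]$ and $b=af-2\dot r_H$. Then $b=0$ at $z=0$. By (3), $b_z\gtrsim1/\varepsilon$ and $|U|\lesssim\varepsilon^{-2}$. With $\partial_v$ taken at fixed $z$, equation (2c) gives

$$\partial_v|\chi_r|^2+\tfrac12\partial_z(b|\chi_r|^2)+\tfrac12b_z|\chi_r|^2=U\,\mathrm{Re}(\bar\chi\chi_r).$$

Put $N=\int_0^{2\Lambda\varepsilon}e^{-\Lambda'z/\varepsilon}|\chi_r|^2dz$. With this weight, the second term has a nonnegative integral. An integration by parts also gives

$$\int_0^{2\Lambda\varepsilon}e^{-\Lambda'z/\varepsilon}|\chi|^2dz\le\frac{2\varepsilon}{\Lambda'}r_H^2|h|^2+\frac{4\varepsilon^2}{\Lambda'^2}N.$$

For a large fixed $\Lambda'$ we obtain

$$\dot N+\frac{N}{C\varepsilon}\le C|h|^2,\qquad N(0)\lesssim\varepsilon^3\left(d(0)^2+\varepsilon\right).\tag{B1}$$

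For $0<s<1$, integrate $\chi_r$ from $z=0$ to $z=s\varepsilon$, and $\psi_r$ from there to $r=1$. This gives

$$\varepsilon|h|^2\le C_s\left(K+|\psi(1)|^2\right)+CsN.$$

For small $s$ the last term is absorbed in (B1). By (18), both $N$ and $\varepsilon|h|^2$ are then bounded by $C(N(0)+\sup X_++\varepsilon^4)$. This proves (25), since $r_H=2M$ at $v_*$.

Next, integrate (B1) in time. Use also $2(D\chi)_r=U\chi$, with $D\chi=r_H\dot h+\dot r_Hh$ on $\mathcal H$. The result is

$$\frac1\varepsilon\int_0^{v_*}\!\!\int_0^{2\Lambda\varepsilon}\left(|\chi_r|^2+|D\chi|^2+\varepsilon^{-2}|\chi|^2\right)dz\,dv\lesssim I.\tag{B2}$$

*The region $r\ge\Lambda\varepsilon$.* All differential operators now refer to the $(v,r)$ plane. Put $\chi_t=\chi_v/a$ and $\chi_*=\nabla r\cdot\nabla\chi=\chi_t+f\chi_r$. Then $f\,\nabla\bar\chi\cdot\nabla\chi=|\chi_*|^2-|\chi_t|^2$, and $f\ge\frac12$ in this region. The field equations give

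$$\Box\chi=\left(W+\frac{\Box r}{r}\right)\chi,\qquad\nabla_a\nabla_br=\tfrac12g_{ab}\Box r-r\tau_{ab},\qquad|\Box r|\lesssim\frac{\varepsilon(1+\varepsilon r)}{r^2},$$

where $\tau_{ab}$ is the trace-free part of $\mathrm{Re}(\nabla_a\bar\phi\nabla_b\phi)$.

Let $\mathcal L=\nabla\bar\chi\cdot\nabla\chi+W|\chi|^2$ and $S_{ab}=\mathrm{Re}(\nabla_a\bar\chi\nabla_b\chi)-\frac12g_{ab}\mathcal L$. For functions $F,G,Z$ of $r$, consider the current

$$J_a=-FS_{ab}\nabla^br+G\,\mathrm{Re}(\bar\chi\nabla_a\chi)+\left(Z-\tfrac12G'\right)|\chi|^2\nabla_ar.$$

Its divergence is

$$\begin{aligned}\nabla^aJ_a={}&-F'|\chi_*|^2+\left(G+\tfrac12fF'\right)\mathcal L+\left(2Z-\frac{F\Box r}{r}\right)\mathrm{Re}(\bar\chi\chi_*)+rFS^{ab}\tau_{ab}\\&+\left[f\left(\tfrac12FW'-\tfrac12G''+Z'\right)+\Box r\left(\tfrac12FW+\frac Gr-\tfrac12G'+Z\right)\right]|\chi|^2.\end{aligned}\tag{B3}$$

In a normalized null frame $(l,n)$, the quartic term is $S^{ab}\tau_{ab}=|l\chi|^2|n\phi|^2+|n\chi|^2|l\phi|^2\ge0$. It can be dropped when $F\ge0$.

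Define

$$F_p=(\varepsilon/r)^p,\qquad G_p=-\tfrac12F_p',\qquad Z_p=-\frac{p(p+2)F_p}{2r^2}.$$

For $f=1$ and $\Box r=0$, their contribution to the quadratic terms of (B3) is

$$\frac{pF_p}{r}\left|\chi_*-\frac{p+2}{2r}\chi\right|^2+\left(\frac{p(p+2)}4-L\right)\frac{F_p}{r^3}|\chi|^2.\tag{B4}$$

The last coefficient vanishes for $p=2\ell$ and equals $\ell+\frac34$ for $p=2\ell+1$. Note also that $F_{2\ell+1}/r=w$. We choose

$$F=F_{2\ell}+\Lambda F_{2\ell+1},\qquad G=-\tfrac12F'-(4\ell+2)w,\qquad Z=Z_{2\ell}+\Lambda Z_{2\ell+1}+\iota\Lambda rw,$$

where $\iota=0$ for $\ell=0$ and $\iota=1$ otherwise. The contributions to (B3) are as follows.

1. The terms (B4) with $p=2\ell+1$ give at least $C^{-1}\Lambda w(|\chi_*|^2+r^{-2}|\chi|^2)$.
2. The coefficient of $\mathcal L$ is $-F'm/r-(4\ell+2)w$, which lies in $[-(4\ell+2)w,-w]$. This term gives at least $w|\chi_t|^2-Cw(|\chi_*|^2+W|\chi|^2)$.
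3. For $\ell\ge1$, the term $\Lambda rw$ in $Z$ gives $2\Lambda rw\,\mathrm{Re}[\bar\chi(\chi_*-(\ell+1)\chi/r)]+\Lambda w|\chi|^2$. Together with (B4) for $p=2\ell$, this is at least $\Lambda w\,(1-\Lambda\varepsilon r/(2\ell))\,|\chi|^2$.
4. All remaining terms contain $f-1$, $\Box r$ or $w''$. They are bounded by $Cw[|\chi_*|^2+(1+r^{-2}+\varepsilon r)|\chi|^2]$.

The constants $C$ here do not depend on $\Lambda$, because $\Lambda\varepsilon/r\le1$. Fix $\Lambda$ large.

For $\ell\ge1$, a negative multiple of $|\chi|^2$ survives only where $\varepsilon r\gtrsim1$, and there $\varepsilon rw\lesssim\varepsilon^{4\ell+3}$. For $\ell=0$, the surviving term is $Cw(1+\varepsilon r)|\chi|^2$. In both cases (14) bounds its radial integral by $C\varepsilon^{4\ell+4}$. Up to this term,

$$\nabla^aJ_a\ge w\left[|\chi_*|^2+|\chi_t|^2+(1+r^{-2})|\chi|^2\right].$$

Multiply $J$ by a cutoff that rises from zero to one on $[\Lambda\varepsilon,2\Lambda\varepsilon]$, and integrate over $0\le v\le v_*$. The term containing the derivative of the cutoff is bounded by (B2). Since $S_{rb}\nabla^br=\frac12(f|\chi_r|^2-W|\chi|^2)$, the fluxes through $v=0$ and $v=v_*$ are at most $C\int(|\chi_r|^2+W|\chi|^2)\,dr\lesssim\varepsilon$. Together with (B2), this gives $\int\mathcal N\,dv\lesssim I$. ∎

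## Appendix C. The radial problem

We prove (34) and (35). Put

$$\Delta=\rho(\rho-r_j),\qquad\Theta=\rho-r_j+r_j\log(\rho/r_j),\qquad\kappa^2=\max(1-\nu^2,0).$$

In the frequency range considered, $\kappa^2+\varepsilon^2\asymp|\xi|+\varepsilon^2$. For $p=e^{i\nu\Theta}Y/\rho$, equation (32) becomes

$$\mathcal Dp:=(\Delta p')'+2i\nu r_j^2p'-(L+\kappa^2\rho^2-\mathcal W)p=\rho e^{i\nu\Theta}\left[(b_0\hat S_1)'+\hat S_0\right],$$

where, for $\rho\le1/\varepsilon$,

$$\mathcal W=\max(\nu^2-1,0)\rho^2+\nu^2\left(r_j\rho+r_j^2+\frac{r_j^3}{\rho}\right)-2\varepsilon^2V_j\rho^2=O(\varepsilon\rho).$$

*The regular solution.* Let $p_0$ be the regular solution of $(\Delta p_0')'=(L+\kappa^2\rho^2)p_0$ with $p_0(r_j)=1$. It is nondecreasing, so integrating the equation gives $p_0'/p_0\le(L+\kappa^2\rho^2)/\rho$.

Let $P=P_\ell(2\rho/r_j-1)$, so that $P\asymp(\rho/\varepsilon)^\ell$. Then $(\Delta P^2(p_0/P)')'=\kappa^2\rho^2Pp_0$. It follows that $p_0\ge P$ and $(p_0/P)'\gtrsim\kappa^2\rho$. Hence

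$$p_0\gtrsim(\rho/\varepsilon)^\ell\,n,\qquad n:=1+\kappa^2\rho^2.$$

Write the regular solution of $\mathcal Dp=0$ as $p_\nu=p_0s$, with $s(r_j)=1$. With the unimodular factor $\mathsf e=(1-r_j/\rho)^{2i\nu r_j}$, the function $s$ satisfies

$$(\mathsf e\,\Delta p_0^2s')'=-\mathsf e\left(2i\nu r_j^2p_0p_0'+\mathcal Wp_0^2\right)s.$$

Integrate this equation, using the monotonicity of $p_0$ and $1-p_0^{-2}\lesssim(\rho-r_j)/\rho$. We find $|s'|\lesssim(\varepsilon^2/\rho^2+\varepsilon)\sup|s|$. For a small fixed $\theta$, it follows that $\frac12\le|s|\le2$ on $[r_j,r_1]$. Thus $|p_\nu|\asymp p_0$ and $|p_\nu'/p_\nu|\lesssim n/\rho$.

*Representation formula.* For any smooth $p$ we have $(\mathsf e\,\Delta p_\nu^2(p/p_\nu)')'=\mathsf e\,p_\nu\mathcal Dp$. Two integrations give

$$p(r_j)=\frac{p(r_1)}{p_\nu(r_1)}-\int_{r_j}^{r_1}\mathcal G\,\mathcal Dp\,d\rho,\qquad\mathcal G=\mathsf e\,p_\nu\int_\rho^{r_1}\frac{d\rho'}{\mathsf e\,\Delta p_\nu^2}.\tag{C1}$$

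Let $\mathsf L=1+\log[\rho/(\rho-r_j)]$. The preceding bounds imply

$$|\mathcal G|\lesssim\frac{\mathsf L}{\rho\,p_0},\qquad\Delta|\mathcal G'|\lesssim\mathsf L\,(\varepsilon/\rho)^\ell.$$

Let $\mathcal R$ be the integral term in (C1), and integrate its $\hat S_1$ part by parts. There are no boundary terms, because $b_0\mathcal G$ vanishes at both ends. The Cauchy-Schwarz inequality gives

$$|\mathcal R|^2\lesssim\varepsilon\,[\hat S]^2\int_{r_j}^{r_1}\mathsf L^2\left(\frac{\rho^2}{n^2}+1+\frac1{\rho^2}\right)d\rho\lesssim\varepsilon\,[\hat S]^2\left[(\kappa+\varepsilon)^{-3}+\varepsilon^{-1}\right]\lesssim\frac{[\hat S]^2}{\varepsilon^2+|\xi|}.$$

This is (34), with $\mathcal Tt=e^{i\nu\Theta(r_1)}/p_\nu(r_1)$.

*The transfer factor.* Define

$$\mathcal T=e^{i\omega_j\Theta(r_1)}\,c_\ell\left(\frac{r_j}{r_1}\right)^\ell\frac{y_j(0)}{y_j(\theta)}.$$

The bound on $|t|$ in (35) follows from the lower bound on $p_0(r_1)$.

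For the last bound, apply (C1) to $p=Py$, where $y=y_j(\varepsilon\rho)$. The ground state equation reads

$$\rho^2y''+2(\ell+1)\rho y'+\left[2\varepsilon^2(\lambda_j-V_j)\rho^2+r_j\rho\right]y=0.$$

We also have $y'=O(\varepsilon)$, $y''=O(\varepsilon^2)$, and

$$\Delta'+\frac{2\Delta P'}{P}=2(\ell+1)\rho+O(\varepsilon),\qquad\nu^2=1+2\varepsilon^2\lambda_j+O(|\xi|+\varepsilon^4).$$

Therefore $|\mathcal D(Py)|\lesssim P\,[\varepsilon^2(1+\rho^{-1})+|\xi|\rho^2]$, and (C1) yields

$$\frac{P(r_1)\,y_j(\theta)}{p_\nu(r_1)}=y_j(0)+O\left(\varepsilon+\frac{|\xi|}{\varepsilon^2}\right).$$

The leading coefficient of the Legendre polynomial gives $P(r_1)=c_\ell^{-1}(r_1/r_j)^\ell(1+O(\varepsilon^2))$. Since $\Theta(r_1)\lesssim1/\varepsilon$, the bound on $|t-1|$ follows. ∎
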